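# Bounds on time-dependent reflection at the localization transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The echo of a short pulse sent onto a semi-infinite Aubry-André chain has a long tail $1/t^{\alpha}$. Simulations have suggested that $\alpha$ drops below the diffusive value $3/2$ near the localization transition. For the golden mean, and for every other frequency of bounded type, we prove that $3/2\le\alpha<2$ at the critical point and that $\alpha=2$ on both sides of it. Thus the asymptotic decay slows down at the transition and nowhere else, and it is never slower than diffusive. The main ingredient is a proof that the critical transfer matrices grow at most polynomially on the spectrum. This also shows that the critical spectrum at the golden mean has positive Hausdorff dimension.

## I. Introduction

The late part of an echo comes from waves that stayed inside a sample for a long time, so it probes transport in the bulk from a single surface. Its intensity decays as $1/t^{3/2}$ for one-dimensional diffusion and as $1/t^2$ under Anderson localization [1]. Ultrasound experiments found an unexpectedly slow decay at a mobility edge [2], which raised the question of how a critical medium reflects.

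Skipetrov and Sinha [3] studied this question numerically in the Aubry-André model, whose transition lies at potential strength $W=4$. Their fits at the golden mean gave $\alpha\simeq2$ in the localized phase, $\alpha\simeq1.5$ at $W=4$, and a minimum $\alpha\simeq1.34$ at $W=3.75$. For Gaussian pulses away from the band center, the critical exponent came close to 1. Earlier heuristic and numerical work on resonance widths and survival probabilities [4] points instead to $\alpha=2-D$, where $D$ is the box dimension of the spectrum. Detailed analytic results on resonances are available for random and periodic chains [5].

Much has recently been proved about the closed critical chain. Becker, Jitomirskaya and Krasovsky [6] bounded the Hausdorff dimension of its spectrum by $1/2$. The dimension is positive for certain frequencies with large continued-fraction coefficients [7] and for almost every frequency [8]. Li and You [9] showed that the second moment spreads diffusively for almost every frequency. All the lower bounds in Refs. [7–9] need large coefficients and exclude the golden mean, and none of these works treats reflection.

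Here we determine $\alpha$ exactly for every $W\neq4$ and prove that $3/2\le\alpha<2$ at $W=4$. The bound $\alpha\ge3/2$ builds on the covers of Ref. [6]. The strict inequality $\alpha<2$, which is the critical slowing down itself, rests on a polynomial bound for the transfer matrices that is, to our knowledge, new. We do not obtain the exact critical value of $\alpha$.

## II. Aubry-André model

The model is
$$\psi_{n-1}+V_n\psi_n+\psi_{n+1}=E\psi_n,\qquad V_n=2\lambda\cos2\pi(x+n\gamma),\qquad\lambda=W/4>0. \tag{1}$$
Angle brackets denote the average over the phase $x\in[0,1)$. The irrational $\gamma\in(0,1)$ is of *bounded type*, meaning that its continued-fraction coefficients are bounded. The golden mean $(\sqrt5-1)/2$ is an example. The Hamiltonian $H$ of the infinite chain has a spectrum $\Sigma$ independent of $x$, and we call the components of $\mathbb R\setminus\Sigma$ gaps. Positive constants $c,C$ may change from line to line but never depend on $x$ or on time. The sign $\asymp$ means that the ratio of the two sides lies between such constants.

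The transfer matrices are
$$A(x)=\begin{pmatrix}E-2\lambda\cos2\pi x&-1\\1&0\end{pmatrix},\qquad A_n(x)=A(x+(n-1)\gamma)\cdots A(x),$$
and the Lyapunov exponent at complex phase is
$$L(\epsilon)=\lim_{n\to\infty}\frac1n\int_0^1\ln\|A_n(x+i\epsilon)\|\,dx=\lim_{n\to\infty}\frac1n\ln\sup_{x\in\mathbb R}\|A_n(x+i\epsilon)\|. \tag{2}$$
We use the following known facts.

**(a)** For $E\in\Sigma$, $L(\epsilon)=\max\{0,\ln\lambda+2\pi|\epsilon|\}$ [10].

**(b)** For $W=4$ and every $N\ge1$, $\Sigma$ is covered by $N$ intervals of total length at most $C/N$. Indeed, Ref. [6] constructs covers by $q_n+q_{n-1}$ intervals of total length $O(1/q_n)$, and successive continued-fraction denominators $q_n$ have bounded ratios for both $\gamma$ and $\gamma/2$.

**(c)** For $W<4$, $\Sigma$ is nowhere dense [11] and has measure $4-W$ [12]. Its bounded gaps can be numbered so that the $j$th has length at most $Ce^{-cj}$ [13]. For almost every $x$ the spectrum is purely absolutely continuous [14].

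**(d)** For $W>4$ and all real $E$, $L(0)\ge\ln\lambda$. For large $n$, the phases with $\|A_n(x)\|<\lambda^{n/2}$ have measure at most $e^{-n^{c}}$, uniformly in $|E|\le2$ [15].

We also need an elementary observation. If $e<e'<e''$ are eigenvalues of $H$ restricted to the sites $1,\dots,n$, then $[e,e'']$ meets $\Sigma$. To see this, combine the three eigenvectors into a vector $\psi\ne0$ that vanishes at sites 1 and $n$. Its extension by zero obeys $\|(H-\frac{e+e''}2)\psi\|\le\frac{e''-e}2\|\psi\|$. The same argument shows that a half-infinite chain has at most one eigenvalue in each gap.

Our new input is proved in Appendix A.

**Theorem 1.** *For $W=4$ there are $C,\kappa>0$ such that*
$$\|A_n(x)\|\le Cn^{\kappa}\qquad\text{for all }E\in\Sigma,\ x\in\mathbb R,\ n\ge1. \tag{3}$$

## III. Time-dependent reflection

Let the medium occupy the sites $n\ge1$, with a free lead on $n\le0$. Denote by $H^+$ the restriction of $H$ to $n\geq1$. For $\operatorname{Im}z>0$ put
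$$m(z)=\big[(H^+-z)^{-1}\big]_{11}=\int\frac{d\mu(y)}{y-z},\qquad s=\frac{m-i}{m+i},\qquad a=\frac{\operatorname{Im}m}{1+|m|^2}.$$
The function $s$ is analytic, $|s|<1$, and $2a\le1-|s|^2\le4a$. At real energies we use boundary values, which exist almost everywhere. In a gap, $m$ is real, has at most one pole, and is increasing elsewhere.

The solution that decays into the medium has $\psi_1/\psi_0=-m$. Matching it to $\psi_n=e^{-ikn}+\tilde re^{ikn}$ in the lead, where $E=2\cos k$ and $0<k<\pi$, gives
$$\tilde r(E)=-\frac{m(E)+e^{-ik}}{m(E)+e^{ik}}. \tag{4}$$
A pulse with spectrum $f$ produces the reflected intensity
$$R(t)=|r(t)|^2,\qquad r(t)=\frac1{2\pi}\int g(E)e^{-iEt}dE,\qquad g=f\tilde r. \tag{5}$$

We assume that $f$ vanishes outside $[-2,2]$, has bounded variation, and is locally Lipschitz in $(-2,2)$. Both pulse shapes of Ref. [3] qualify. The conventions used there differ only by complex conjugation and a power of $e^{ik}$ that can be absorbed in $f$.

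A pulse is *interior* if its support is a compact subset of $(-2,2)$, as for a narrow parabolic pulse. It *overlaps* $\Sigma$ if $f\ne0$ at some point of $\Sigma\cap(-2,2)$. In that case we fix a compact interval $I\subset(-2,2)$ around this point on which $|f|\ge c$. Pulses with $f(0)\neq0$ always overlap $\Sigma$, because the integrated density of states at $E=0$ equals $1/2$, which is not a gap label.

Since $R(t)$ may oscillate, we measure its decay by the energy returning after time $T$ and by the truncated mean delay:
$$S(T)=\int_T^\infty R(t)\,dt,\qquad\tau(T)=\int_0^\infty\min(t,T)R(t)\,dt=\int_0^TS(t)\,dt.$$
The decay exponent is defined by
$$\alpha=\sup\Big\{\beta:\int_1^\infty t^{\beta-1}\langle R(t)\rangle dt<\infty\Big\}. \tag{6}$$
This is the usual exponent whenever $\langle R\rangle$ follows a power law. A bound $\langle S\rangle\le CT^{-\nu}$ gives $\alpha\ge1+\nu$. Moreover, $\min(t,T)\le t^{\beta-1}T^{2-\beta}$ for $1\le\beta\le2$. Hence $\langle\tau\rangle\ge cT^\delta$ gives $\alpha\le2-\delta$, and $\langle\tau\rangle\to\infty$ gives $\alpha\le2$.

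Three estimates connect these quantities with $m$.

*Variation.* For $|t|\ge T$, the mean of $|e^{iut}-1|^2$ over $|u|\le2/T$ is at least 1. Plancherel's theorem therefore gives $2\pi S(T)\le\sup_{|u|\le2/T}\|g(\cdot+u)-g\|_2^2$. For any splitting $g=g_1+g_2$, it follows that
$$S(T)\le C\big[\|g_1\|_2^2+\|g_2\|_\infty\mathrm{TV}(g_2)/T\big], \tag{7}$$
where TV is the total variation.

*Causality.* For fixed $E$, the map $s\mapsto\tilde r$ is a Möbius automorphism of the unit disk, and it depends smoothly on $E\in(-2,2)$. For an interior pulse we can thus write
$$g(E)=F(E,s(E)),\qquad F(E,s)=\sum_{j\ge0}f_j(E)s^j,\qquad|F(E,s)-F(E,s')|\asymp|f(E)||s-s'|. \tag{8}$$
The $f_j$ have a common compact support and exponentially decreasing Lipschitz norms. By the Paley–Wiener theorem, multiplication by $s(E)^j$ cannot increase the energy that a signal carries at times $t<-u$. Summing over $j$, we get
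$$\int_{-\infty}^{-u}R(t)\,dt\le C/u^2. \tag{9}$$

*Complex energies.* For an interior pulse and $T\ge1$,
$$1+\tau(T)\asymp1+T\int|f(E)|^2a(E+i/T)\,dE\qquad\text{if}\quad T\int_{\mathbb R}(1-|s(E)|^2)\,dE\le1, \tag{10}$$
with constants that depend only on $f$.

To prove this, put $\eta=1/T$ and $z=E+i\eta$. Let $P_z$ be the average over a Lorentzian of center $E$ and half-width $\eta$, and let
$$\mathrm{Var}_z(g)=P_z|g|^2-|P_zg|^2=\tfrac12\iint|g(y)-g(y')|^2dP_z(y)\,dP_z(y').$$
Plancherel's theorem gives $\int\mathrm{Var}_z(g)\,dE=2\pi\int(1-e^{-2\eta|t|})R(t)\,dt$. Together with Eq. (9), this shows that $1+\tau(T)\asymp1+T\int\mathrm{Var}_z(g)\,dE$.

Now replace $g(y)=F(y,s(y))$ by $F(E,s(y))$. This changes $\mathrm{Var}_z^{1/2}$ by a function of $E$ whose squared $L^2$ norm is at most
$$C\int\min(u^2,1)\frac{\eta\,du}{u^2+\eta^2}\le C\eta.$$
By Eq. (8), the new variance is comparable to $|f(E)|^2\mathrm{Var}_z(s)$. Since $s$ is analytic, $\mathrm{Var}_z(s)=1-|s(z)|^2-P_z(1-|s|^2)$. The integral of the last term is at most $\eta$ by hypothesis, and Eq. (10) follows.

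## IV. Results

**Theorem 2.** *Let $\gamma$ be of bounded type, and let $T$ be sufficiently large.*

*(i) Let $W=4$. There is $\delta>0$, depending only on $\gamma$, such that for every phase and every pulse overlapping $\Sigma$,*
$$S(T)\le CT^{-1/2},\qquad cT^{\delta}\le\tau(T)\le CT^{1/2}. \tag{11}$$
*Hence $3/2\le\alpha\le2-\delta$.*

*(ii) Let $W\ne4$. For every interior pulse overlapping $\Sigma$, $\langle S(T)\rangle\le(\ln T)^C/T$ and $\alpha=2$.*

*(iii) For an interior pulse overlapping the critical spectrum, $cT^\delta\le\langle\tau(T)\rangle\le CT^{1/2}$ holds as long as $T\le1/|W-4|$, with constants independent of $W$.*

### A. Critical point

Suppose that $N$ intervals of total length $\ell$ cover $\Sigma$. Let $g_1$ be the part of $g$ on these intervals and within $1/T$ of the band edges $\pm2$. Then $\|g_1\|_2^2\le C(\ell+1/T)$.

The rest of the band consists of at most $2N+2$ intervals $J$ on which $m$ is real, finite and increasing. There $\tilde r=-e^{-2i\vartheta}$, with $\vartheta=\arg(m+e^{ik})\in(0,\pi)$. We have $\partial_m\vartheta<0$, $|\partial_k\vartheta|\le1/\sin k$ and $|dk/dE|=1/(2\sin k)$, so $d\vartheta/dE\le2/(4-E^2)$. The variation of $\vartheta$ on $J$ is therefore at most $\pi+4\int_JdE/(4-E^2)$. Summing over $J$ and using Eq. (7), we find
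$$S(T)\le C\Big[\ell+\frac{N+\ln T}{T}\Big]. \tag{12}$$
Fact (b) with $N=\lceil\sqrt T\rceil$ gives both upper bounds in Eq. (11).

For the lower bound, define
$$K_n=\sum_{j=0}^n\ \sup_{E\in\Sigma,\,x\in\mathbb R}\|A_j(x)\|^2.$$
Appendix B shows that for any $W$, all phases and all large $n$,
$$T\int_Ia(E+i/T)\,dE\ge cn\qquad\text{whenever }T\ge2K_n. \tag{13}$$
At $W=4$ the spectrum has zero measure by (b), so $|s|=1$ almost everywhere and Eq. (10) applies. Theorem 1 gives $K_n\le Cn^{2\kappa+1}$. Taking the largest $n$ allowed in Eq. (13), we obtain for interior pulses
$$\tau(T)\ge cT^\delta,\qquad\delta=\frac1{2\kappa+1}.$$

For a general pulse, take a smooth function $\chi$ with compact support in $(-2,2)$ and $\chi=1$ on $I$. Replacing $f$ by the interior pulse $\chi f$ convolves $r(t)$ with a rapidly decreasing function. The weight $\varpi(t)=1+\min(\max(t,0),T)$ satisfies $\varpi(t+u)\le(1+|u|)\varpi(t)$. Minkowski's inequality then gives $\tau_{\chi f}\le C(1+\tau_f)$, which completes the proof of (i).

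### B. Localized phase

Let $W>4$. Let $(\cos\theta_n,\sin\theta_n)$ be the direction most contracted by $M=A_n(x+\gamma)$, the matrix that maps $(\psi_1,\psi_0)$ to $(\psi_{n+1},\psi_n)$. With $G=M^{\mathsf T}M$ we have $e^{2i\theta_n}=-Z/|Z|$, where $Z=G_{11}-G_{22}+2iG_{12}$. Since $Z$ is a nonzero polynomial in $E$ of degree at most $2n$, the total variation of $e^{2i\theta_n}$ is at most $2\pi n$.

Applying the next transfer matrix to this direction gives the standard bound $|\sin(\theta_{n+1}-\theta_n)|\le C\|M\|^{-2}$. By Oseledets' theorem, for almost every $(E,x)$ the directions converge to the initial data of a decaying solution. Hence $m=-\cot\theta_\infty$, that is, $s=e^{2i\theta_\infty}$. Fact (d) now yields
$$\big\langle|s-e^{2i\theta_n}|\big\rangle\le C\sum_{j\ge n}\big(\lambda^{-j}+e^{-j^c}\big).$$
Use Eq. (7) with $g_2=F(E,e^{2i\theta_n})$ and with $n$ a sufficiently high power of $\ln T$. This gives $\langle S(T)\rangle\le(\ln T)^C/T$, so $\alpha\ge2$.

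For almost every phase, $|s|=1$ almost everywhere, so Eqs. (10) and (13) apply. The trivial bound $K_n\le e^{Cn}$ gives $\langle\tau(T)\rangle\ge c\ln T$. Thus $\alpha=2$.

### C. Extended phase

Let $W<4$. Let $m_-$ be the analog of $m$ for the sites $n\le-1$ of the infinite chain (1), and put
$$\hat m=m_-+z-V_0,\qquad\hat s=\frac{\hat m-i}{\hat m+i}.$$
By (a), $L(0)=0$ on $\Sigma$. Kotani theory [16] then states that $m=-\hat m^*$ and $\operatorname{Im}m>0$ for almost every $x$ and almost every $E\in\Sigma$. The first identity is equivalent to $s=\hat s^*$.

Write $g=F(E,\hat s^*)+d$. The first term is anticausal, so the argument for Eq. (9) bounds its energy at $t>T$ by $C/T^2$. The remainder $d$ vanishes almost everywhere on $\Sigma$. Its variation in each gap is at most $C$, because $s$ and $\hat s$ each turn monotonically through at most $4\pi$ there.

Apply Eq. (7) to $d$, assigning the unbounded gaps and the first $n$ gaps in (c) to $g_2$. We get
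$$S(T)\le C\big(T^{-2}+e^{-cn}+n/T\big).$$
Choosing $n$ proportional to $\ln T$ gives $\langle S(T)\rangle\le C\ln T/T$, so $\alpha\ge2$.

Suppose that $\alpha>2$. By the Cauchy–Schwarz inequality and Eq. (9), $r(t)$ is then integrable for almost every phase, so $g$ agrees almost everywhere with a continuous function. Since $|g|=|f|$ in the gaps, which are dense, $|\tilde r|=1$ almost everywhere on $I$. But $\Sigma\cap I$ has positive measure by (c), and almost everywhere on it $\operatorname{Im}m>0$, so that $|\tilde r|<1$. This contradiction completes the proof of (ii).

### D. Vicinity of the transition

Let $|W-4|\le\eta=1/T$. The difference $\Delta V$ between the potentials at strengths $W$ and 4 has norm at most $\eta/2$. Add $\xi\Delta V$ to the critical potential, with $\xi$ complex. For $|\xi|<2$, the operator $E+i\eta-\xi\Delta V$ has positive imaginary part. Thus $\xi\mapsto s(E+i\eta)$ maps this disk analytically into the unit disk. By the Schwarz–Pick lemma, the values of $1-|s|^2$ at $\xi=0$ and $\xi=1$ differ by at most a factor of 3.

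The hypothesis of Eq. (10) holds for $W>4$ and almost every phase by Sec. IV B. It holds for $W<4$ because $\Sigma$ has measure $4-W\le1/T$. Therefore $1+\langle\tau(T)\rangle$ is comparable to its critical value, which proves (iii).

## V. Discussion

The exponents below $3/2$ reported in Ref. [3] cannot be asymptotic. At $W=3.75$, where the fits gave $1.34$, the parabolic pulse has $\alpha=2$. At $W=4$, Eq. (11) excludes an asymptotic law $1/t^{1+\varepsilon}$ with $\varepsilon<1/2$, even for a Gaussian pulse centered in a gap and cut at the band edges. This does not conflict with the simulated curves, which cover a finite range of times. Part (iii) shows that critical behavior survives near the transition over a window that diverges as $W\to4$, although the window we prove is too short to cover those simulations.

Applying Eq. (12) to covers by intervals of length $1/T$ gives
$$\alpha\ge2-\overline D,$$
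where $\overline D$ is the upper box dimension of $\Sigma$. This proves one half of the relation suggested by Ref. [4]. If the numerical estimate $D\simeq0.498$ for the golden mean [17] is accurate, the critical exponent lies strictly above $3/2$. Whether $\alpha=2-D$ remains open. Our $\delta$ comes from a compactness argument and is not explicit.

Theorem 1 also has consequences for the closed critical chain. For $E\in\Sigma$, expanding the product $A_n$ in $\eta$ bounds its norm at energy $E+i\eta$ by $Cn^\kappa(1+C\eta n^\kappa)^n$. The Lyapunov exponent at that energy is therefore at most $C(n^{-1}\ln n+\eta n^\kappa)$. By the Thouless formula it is at least $\frac{\ln2}2\,\mathcal N([E-\eta,E+\eta])$, where $\mathcal N$ is the density-of-states measure. Taking $n\asymp\eta^{-1/(1+\kappa)}$, we obtain
$$\mathcal N([E-\eta,E+\eta])\le C\eta^{1/(1+\kappa)}\ln(1/\eta).$$
Thus the integrated density of states is Hölder continuous. By the mass distribution principle, the Hausdorff dimension of $\Sigma$ is at least $1/(1+\kappa)$. This covers every frequency of bounded type, including the golden mean left open by Refs. [7,8].

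## VI. Conclusion

For frequencies of bounded type, the reflection exponent of the Aubry-André chain equals 2 in both the extended and the localized phase. At the transition it is strictly smaller than 2 but not smaller than $3/2$, and the bounds behind this statement hold for every phase of the potential. An asymptotic exponent below 2 therefore identifies the critical point. Its exact value remains to be found.

## Appendix A: Growth of critical transfer matrices

We prove Theorem 1 by renormalization. The renormalization step is the monodromization of Buslaev and Fedotov [18], who showed that it can preserve trigonometric polynomials of fixed order. It is closely related to the scheme of Avila and Krikorian [19], and Koch [20] studied a fixed point of such a scheme at the golden mean. What we add is a uniform bound on all the renormalized matrices.

Let $\mathcal D$ be the set of irrationals in $(0,1)$ whose continued-fraction coefficients are bounded by a fixed integer. It is compact, and the map $\gamma\mapsto\gamma'=1/\gamma\bmod1$ sends it continuously into itself. Put $\rho=\max\mathcal D<1$, $w=e^{2\pi ix}$, $\omega=e^{2\pi i\gamma}$ and $\mathbb S_h=\{|\operatorname{Im}x|<h\}$.

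A *cocycle* on $\mathbb S_h$ is a pair $(\gamma,A)$, where $\gamma\in\mathcal D$ and $A:\mathbb S_h\to SL(2,\mathbb C)$ is holomorphic and 1-periodic. We call it *critical* if $L(\epsilon)=2\pi|\epsilon|$ for $|\epsilon|<h$. By (a), the transfer matrix at $W=4$ and $E\in\Sigma$ is critical. A *conjugation* replaces $A(x)$ by $B(x+\gamma)^{-1}A(x)B(x)$, where $B:\mathbb S_h\to SL(2,\mathbb C)$ is holomorphic and $B(x+1)=\pm B(x)$. It preserves $L$.

We use three further known results.

**(e)** If $L(\epsilon)$ is positive and affine on an open interval, the cocycle is uniformly hyperbolic on the corresponding strip. Its stable and unstable directions are then distinct, periodic and holomorphic there [10].

**(f)** For analytic periodic $2\times2$ matrix functions, invertible or not, $L(0)\in[-\infty,\infty)$ is jointly continuous in $(\gamma,A)$ at irrational $\gamma$ (Theorem 1.5 of Ref. [21]).

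**(g)** Holomorphic vector bundles on an annulus are trivial. On the Riemann sphere, every rank-two bundle is a sum $\mathcal O(l_1)\oplus\mathcal O(l_2)$ [22].

**Lemma.** *There is a constant $b$, depending only on $\mathcal D$, such that every critical cocycle is conjugate on its strip to a matrix*
$$P=P_{-1}w^{-1}+P_0+P_1w \tag{A1}$$
*with $|P|\le b$. Here $|P|$ is the largest modulus of the twelve coefficients.*

*Proof. Step 1: reduction to the form (A1).* By (e) and (g), on $0<\operatorname{Im}x<h$ there is a periodic holomorphic matrix $B_+$ of determinant one that conjugates $A$ to $\operatorname{diag}(\zeta,1/\zeta)$. The mean of $\ln|\zeta|$ on the line $\operatorname{Im}x=\epsilon$ is $2\pi\epsilon$. Hence $\zeta=c_+w^{-1}e^{\varphi}$, with $\varphi$ periodic and of zero mean.

Since $|\omega^n-1|\ge c/|n|$, Fourier series solve $\varphi(x)=u(x+\gamma)-u(x)$ in the same open strip. Multiply $B_+$ on the right by $\operatorname{diag}(e^u,e^{-u})$. The conjugated matrix becomes $D_+=\operatorname{diag}(c_+/w,\,w/c_+)$. In the same way, on $-h<\operatorname{Im}x<0$ a matrix $B_-$ conjugates $A$ to $D_-=\operatorname{diag}(c_-w,\,1/(c_-w))$.

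Cover the $w$ sphere by the annulus $\mathbb S_h/\mathbb Z$, the disk $|w|<1$, and the disk $|w|>1$ including $\infty$. Glue trivial rank-two bundles on these sets by $v=B_\pm v_\pm$, where $v$ is the fiber coordinate over the annulus and $v_\pm$ are those over the two disks. The result is $\mathcal O(l_1)\oplus\mathcal O(l_2)$ with $l_1\ge l_2$.

We can make this bundle trivial. If $l_1>l_2$, at least one of the two coordinate axes in the fiber at $w=0$ differs from the fiber of $\mathcal O(l_1)$. We may choose the summand $\mathcal O(l_2)$ to pass through that axis, because $\mathcal O(l_1-l_2)$ has a section that does not vanish at 0. Multiply the other column of $B_+$ by $w$. This retains exactly the sections whose value at 0 lies on the chosen axis, so the bundle becomes $\mathcal O(l_1-1)\oplus\mathcal O(l_2)$. Repeat until $l_1=l_2$, and then multiply $B_+$ by $w^{l_2}$. The bundle is now trivial, $\det B_+$ is a power of $w$, and the entries of $D_+$ have changed only by constant factors.

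A global frame is a holomorphic invertible matrix $B$ on the annulus with $B=B_\pm F_\pm$, where $F_\pm$ are holomorphic and invertible on the two disks. Its determinant extends meromorphically to the sphere with no zero or pole except possibly at 0. It is therefore constant, and we normalize it to 1. On the overlaps,
$$B(\omega w)^{-1}A\,B(w)=F_\pm(\omega w)^{-1}D_\pm(w)F_\pm(w).$$
The left side thus extends to the sphere with at most simple poles at 0 and $\infty$, so it has the form (A1).

*Step 2: the uniform bound.* For a critical cocycle, let $\Lambda$ be the infimum of $|P|$ over its conjugates of the form (A1). Suppose that $\Lambda_j\to\infty$ along a sequence of critical cocycles. Choose conjugates with $|P^{(j)}|\le2\Lambda_j$. Along a subsequence, $\gamma_j\to\gamma\in\mathcal D$ and $P^{(j)}/\Lambda_j\to Q$, where $Q\neq0$ and $\det Q\equiv0$. The Lyapunov exponent of $P^{(j)}/\Lambda_j$ on the real line is $-\ln\Lambda_j$. By (f), that of $Q$ is $-\infty$.

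Factor $wQ=p(w)\,u(w)v(w)^{\mathsf T}$, where $p$ is a polynomial and $u,v$ are polynomial vectors without zeros. Then $\deg p+\deg u+\deg v\le2$. The Lyapunov exponent of $Q$ is
$$\int_0^1\ln\big|p(w)\,v(\omega w)^{\mathsf T}u(w)\big|\,dx,$$
so $v(\omega w)^{\mathsf T}u(w)\equiv0$. Therefore $u(w)$ is a constant multiple of $(v_2(\omega w),-v_1(\omega w))^{\mathsf T}$, and $u$ and $v$ have the same degree, either 0 or 1.

In degree 0, $Q$ is a scalar function times a constant nilpotent matrix. A fixed constant conjugation makes $|Q|<1$. The same conjugation makes $|P^{(j)}|<\Lambda_j$ for large $j$, which is a contradiction.

In degree 1, $p$ is constant and the two coefficient vectors of $v$ are independent. After a fixed constant conjugation we may take $v=(w,-1)^{\mathsf T}$, so that
$$Q=c_0\begin{pmatrix}1&-1/w\\\omega w&-\omega\end{pmatrix},\qquad c_0\ne0.$$
The only eigenline of the coefficient $Q_1$ is the second axis, and the only eigenline of $Q_{-1}$ is the first. The eigenlines of $P^{(j)}_{\pm1}$ converge to these axes. After constant conjugations tending to the identity, we may therefore assume that
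$$\big(P^{(j)}_1\big)_{12}=\big(P^{(j)}_{-1}\big)_{21}=0.$$
Now conjugate by $\operatorname{diag}(e^{-i\pi x},e^{i\pi x})$. Apart from constant phases, this multiplies the upper right entry by $w$ and the lower left entry by $1/w$. The two vanishing coefficients ensure that the form (A1) is preserved. The limit becomes
$$c_0e^{i\pi\gamma}\begin{pmatrix}1&-1\\1&-1\end{pmatrix},$$
which is the case of degree 0 already excluded. ∎

*The renormalization step.* Let $(\gamma,A)$ be critical on $\mathbb S_h$. The identification $(x,v)\sim(x+\gamma,A(x)v)$ defines a bundle on the annulus $\mathbb S_h/\gamma\mathbb Z$. By (g), there is a holomorphic invertible solution of
$$\Psi(x+\gamma)=A(x)\Psi(x). \tag{A2}$$
Dividing one column by the $\gamma$-periodic determinant makes $\det\Psi=1$. Define
$$A'(y)=\Psi(\gamma y+1)^{-1}\Psi(\gamma y).$$
This function is 1-periodic, so $(\gamma',A')$ is a cocycle on the wider strip $\mathbb S_{h/\gamma}$. Its products are $A'_l(x/\gamma)=\Psi(x+l)^{-1}\Psi(x)$.

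Write $x+n\gamma=\tilde x+l$, with $l$ an integer and $\operatorname{Re}x,\operatorname{Re}\tilde x\in[0,1)$. Then $|l-n\gamma|\le1$ and
$$A_n(x)=\Psi(\tilde x)\,A'_l(\tilde x/\gamma)^{-1}\,\Psi(x)^{-1}. \tag{A3}$$
Matrices in $SL(2,\mathbb C)$ have the same norm as their inverses, and $\tilde x/\gamma$ covers a full period as $\operatorname{Re}x$ varies. Equations (2) and (A3) therefore give $L(\epsilon)=\gamma L_{A'}(\epsilon/\gamma)$. Thus $(\gamma',A')$ is again critical.

*Continuity of the step.* Suppose that $\gamma_j\to\gamma$ and $A^{(j)}\to A$ locally uniformly on $\mathbb S_1$, and fix $h$ with $\rho<h<1$. We claim that for large $j$, Eq. (A2) for $(\gamma_j,A^{(j)})$ has solutions $\Psi_j$ of determinant one that tend to $\Psi$ locally uniformly on $\mathbb S_h$.

The matrices $G_j(x)=\Psi(x+\gamma_j)^{-1}A^{(j)}(x)\Psi(x)$ tend to the identity. Take a smooth function $\chi$ on $[0,1]$ that equals 0 near 0 and 1 near 1. For $0\le\operatorname{Re}x\le\gamma_j$ and $|\operatorname{Im}x|\le h$, set
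$$\Phi_j(x)=\exp\big[\chi(\operatorname{Re}x/\gamma_j)\ln G_j(x-\gamma_j)\big].$$
The rule $\Phi_j(x+\gamma_j)=G_j(x)\Phi_j(x)$ extends $\Phi_j$ smoothly to the strip. The matrix $\Omega_j=\Phi_j^{-1}\bar\partial\Phi_j$ is $\gamma_j$-periodic and tends to zero uniformly.

The periodic Cauchy transform, with kernel $\gamma_j^{-1}\cot[\pi(x-y)/\gamma_j]$, is a right inverse of $\bar\partial$ on $\mathbb S_h/\gamma_j\mathbb Z$. It is bounded in the supremum norm, uniformly in $j$. A Neumann series thus gives a periodic solution of $\bar\partial U_j=-\Omega_jU_j$ that tends to the identity. The product $\Phi_jU_j$ is holomorphic, and $\Psi_j=\Psi\Phi_jU_j/\sqrt{\det U_j}$ proves the claim.

*Proof of Theorem 1.* Choose $b_1$ so that $b_1-1$ bounds, on the closure of $\mathbb S_1$, all matrices (A1) with $|P|\le b$ and all one-step transfer matrices with $W=4$ and $|E|\le4$. Let $\mathcal K$ be the set of critical cocycles on $\mathbb S_1$ with $\|A\|\le b_1$. By Montel's theorem and (f), $\mathcal K$ is compact under locally uniform convergence. Put
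$$\Pi(n)=\sup\big\{\|A_l(x)\|:(\gamma,A)\in\mathcal K,\ x\in\mathbb R,\ 0\le l\le n\big\}\le b_1^n.$$
We claim that there is a single constant $C$ such that
$$\|A_n(x)\|\le C\,\Pi(\rho n+1)\qquad\text{for all }(\gamma,A)\in\mathcal K,\ x\in\mathbb R,\ n\ge0. \tag{A4}$$

Otherwise, there is a sequence $(\gamma_j,A^{(j)})\to(\gamma,A)$ in $\mathcal K$ whose best constants in Eq. (A4) tend to infinity. Renormalize the limit. The Lemma provides a matrix $B$ on $\mathbb S_{1/\gamma}$ that conjugates $A'$ to a matrix bounded by $b_1-1$ on the closure of $\mathbb S_1$.

Renormalize $A^{(j)}$ using $\Psi_j$, and conjugate the result by this same $B$. Since $h/\gamma_j\ge h/\rho>1$ and $\gamma_j'\to\gamma'$, the resulting critical cocycles converge uniformly on the closure of $\mathbb S_1$. They therefore belong to $\mathcal K$ for large $j$. Equation (A3) now gives Eq. (A4) for $A^{(j)}$ with the constant
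$$\sup_{[0,1]}\|\Psi_j\|^2\,\sup_{\mathbb R}\|B\|^2.$$
This stays bounded as $j\to\infty$, which is a contradiction.

Thus $\Pi(n)\le C\,\Pi(\frac{1+\rho}2n)$ for $n\ge2/(1-\rho)$. Iterating $O(\ln n)$ times gives $\Pi(n)\le Cn^\kappa$. The transfer matrices with $W=4$ and $E\in\Sigma$ belong to $\mathcal K$, so Eq. (3) follows. ∎

## Appendix B: Counting the states coupled to the lead

We prove Eq. (13). Bounds on transfer matrices have long been used to obtain lower bounds on transport in closed chains [23]. For the open chain we need to control two spectral measures at once. These are $\mu$ and the corresponding measure $\mu_1$ of the chain on $n\ge2$, which are related by
$$-\frac1{m(z)}=z-V_1+\int\frac{d\mu_1(y)}{y-z}. \tag{B1}$$

Let $e_1<\dots<e_n$ be the eigenvalues of the block $[1,n]$, and let $J=[e_{i-4},e_{i+4}]$ span nine consecutive ones. We first show that
$$\mu(J)\ge1/K_n,\qquad\mu_1(J)\ge1/K_n,\qquad|J|\ge1/(2K_n). \tag{B2}$$

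By Sec. II there is $E_*\in\Sigma\cap[e_{i-1},e_{i+1}]$. Let $\psi$ and $\varphi$ solve Eq. (1) at $E_*$, with $(\psi_1,\psi_0)=(1,0)$ and $(\varphi_1,\varphi_0)=(0,1)$. Their squared norms on $[1,n]$ are at most $K_n$.

Change the last diagonal entry of the block so that $E_*$ becomes an eigenvalue. If $\psi_n=0$, delete the last site instead. The eigenvalues of the modified block are the nodes of a Gauss-type quadrature for $\mu$, with weight $1/\|\psi\|^2$ at $E_*$. By the Chebyshev–Markov–Stieltjes inequalities [24], the interval between the two neighbors of a node has $\mu$-measure at least the weight of that node.

By interlacing, each $[e_j,e_{j+1}]$ contains a node. Both neighbors of $E_*$ therefore lie in $J$, which proves the first inequality in Eq. (B2). The same construction for the block $[2,n]$ places a node in each $[e_j,e_{j+2}]$ and proves the second.

For the third, let $y\in J$ be a neighbor of $E_*$ in the first quadrature, and let $\psi'$ be its eigenvector with $\psi'_1=1$. Variation of constants expresses $\psi'-\psi$ as $y-E_*$ times a triangular matrix applied to $\psi'$. The entries of this matrix are $\pm(\psi_j\varphi_l-\varphi_j\psi_l)$, so its norm is at most $2K_n$. Since $\psi'$ is orthogonal to $\psi$,
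$$\|\psi'\|\le\|\psi'-\psi\|\le2K_n|y-E_*|\,\|\psi'\|.$$
This completes the proof of Eq. (B2).

Now let $\eta=1/T\le1/(2K_n)$, and evaluate $m$ and $a$ at $E+i\eta$. Because $|J|\ge\eta$, every $y\in J$ satisfies $\int_J\eta\,dE/[(E-y)^2+\eta^2]\ge\pi/4$. Equations (B1) and (B2) give
$$\int_J\operatorname{Im}m\,dE\ge\eta,\qquad\int_J\operatorname{Im}(-1/m)\,dE\ge\eta.$$
There are three cases.

1. If $|m|\le2$ throughout $J$, then $a\ge\frac15\operatorname{Im}m$.
2. If $|m|\ge1/2$ throughout $J$, then $a\ge\frac15\operatorname{Im}(-1/m)$.
3. Otherwise, $\arctan|m|$ varies on $J$ by at least $\arctan2-\arctan\frac12>\frac15$. The bound $|m'|\le\operatorname{Im}m/\eta$ gives $a\ge\eta\,\big|\partial_E\arctan|m|\big|$.

In every case, $\int_Ja\,dE\ge\eta/5$.

Finally, the normalized counting measure of the $e_j$ converges weakly to $\mathcal N$, uniformly in $x$, by unique ergodicity. The support of $\mathcal N$ is $\Sigma$, which meets the interior of $I$. For large $n$, the interval $I$ therefore contains at least $cn$ disjoint intervals $J$ of the above kind. Summing over them proves Eq. (13). ∎
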